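# Discreteness and finiteness in the local Langlands correspondence over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a local field of characteristic $p>0$. We prove that the Genestier–Lafforgue (equivalently, Fargues–Scholze) parametrization has finite fibres, and that it attaches discrete parameters to square-integrable representations. There is no hypothesis on $G$ or on $p$. This answers a question of Gan–Harris–Sawin and proves Harris's conjectures on incorrigible representations in a stronger form.

## 1. Introduction

Let $F$ be a local field of characteristic $p$, with Weil group $W_F$ and inertia group $I_F$. Let $G$ be a connected reductive group over $F$. Fix a prime $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$.

Genestier and Lafforgue [GL] attach to each irreducible smooth representation $\pi$ of $G(F)$ a semisimple parameter $\varphi_\pi:W_F\to{}^LG$. By Li-Huerta [LH], it is also the Fargues–Scholze parameter [FS].

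The *semisimplification* of an $L$-parameter $\phi:W_F\times SL_2\to{}^LG$ is $\gamma\mapsto\phi(\gamma,d_\gamma)$, where $d_\gamma=\mathrm{diag}(|\gamma|^{1/2},|\gamma|^{-1/2})$. The parameter $\phi$ is *discrete* if its centralizer in $\hat G$ is finite modulo $Z(\hat G)^{W_F}$.

**Theorem A.** *If $\pi$ is essentially square-integrable, then $\varphi_\pi$ is the semisimplification of a discrete $L$-parameter.*

**Theorem B.** *Let $I'\subset I_F$ be an open subgroup. The representations $\pi$ for which $\varphi_\pi$ is trivial on $I'$ lie in finitely many Bernstein components. The map $\pi\mapsto\varphi_\pi$ has finite fibres.*

**Corollary C.** *The map $\pi\mapsto\varphi_\pi$ lifts canonically to a map $\mathcal L$ from irreducible representations to $L$-parameters with these properties:*

1. *The fibres of $\mathcal L$ are finite.*
2. *$\pi$ is essentially square-integrable if and only if $\mathcal L(\pi)$ is discrete.*
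3. *$\pi$ is tempered if and only if $\mathcal L(\pi)$ is bounded on $W_F$.*

Call $\pi$ *pure* if the eigenvalues of $\varphi_\pi(\mathrm{Frob})$ on $\hat{\mathfrak g}=\mathrm{Lie}\,\hat G$ have absolute value $1$. Purity in the sense of [Ha] or [GHS] implies this.

**Corollary D.** *The parameter $\varphi_\pi$ is irreducible if and only if $\pi$ is supercuspidal and pure. If $G$ is split, $\pi$ is pure and $\varphi_\pi$ is unramified, then $\pi$ has a nonzero Iwahori-fixed vector.*

Harris [Ha, Conjectures 4.4 and 4.5] conjectured that a pure supercuspidal representation acquires an Iwahori-fixed vector, and so ceases to be supercuspidal, after a suitable sequence of cyclic base changes. (Tori must be excluded from the second assertion.) Base change restricts parameters, and over some solvable extension of $F$ the group splits and the parameter becomes unramified. So Corollary D proves these conjectures, and its statement does not presuppose that base change exists.

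### Previous results

For $GL_n$ the theorems are part of the correspondence of Laumon–Rapoport–Stuhler [LRS]. Ganapathy–Varma [GV] constructed the correspondence for split classical groups, with restrictions on $p$. For general groups, the strongest results I know are these.

* Gan–Harris–Sawin [GHS] lifted the parameter of a tempered representation to a tempered $L$-parameter when $p>3$, and Li-Huerta [LH] did so for all $p$. This gives the map $\mathcal L$ and property 3. Property 2 is explicitly left open in [GHS].
* Toward Corollary D, [GHS] proves that $\varphi_\pi$ is *ramified* if $\pi$ is a pure, compactly induced supercuspidal, $G$ is unramified and not a torus, and the residue field has more than five elements.
* Cotner–Feng [CF] prove finiteness of fibres when $G$ is tamely ramified and $p$ does not divide the order of the Weyl group. Their result includes $p$-adic fields. Under the same hypotheses they compute $\varphi_\pi|_{I_F}$ for supercuspidal $\pi$, and show that $\varphi_\pi$ is irreducible exactly when $\pi$ is non-singular.

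For general $G$, Theorem A is therefore new even when $p$ is large. Theorem B is new for small $p$ and for wildly ramified groups, where supercuspidal representations have not been classified.

We do not prove that $\mathcal L$ is surjective; see [BPHT] for a conditional result. We do not describe the internal structure of its fibres, and we do not treat $p$-adic fields.

### Method

Both proofs start from an exact trace formula (§3).

For Theorem A we place $\pi$ in a formal family of cusp forms, and show that the local Galois representations in this family are versal. As $\pi$ is rigid, every deformation of the local parameter has the same semisimplification. This forces discreteness. The family comes from Taylor–Wiles patching, which [BHKT] adapted to this setting. We use Scholze's ultrafilter formalism [Sc]. Following an idea of Pan and of Newton–Thorne [NT], we work at a point of characteristic zero, so no residual hypothesis is needed.

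For Theorem B we express the formal degree of $\pi$ as a fixed finite combination of values of its character. An integrality argument bounds these values independently of $\pi$.

## 2. Results used

### 2.1 Parameters

**(L1)** The map $\pi\mapsto\varphi_\pi$ is compatible with normalized parabolic induction, twists, central characters, the correspondence for tori, and pullback along homomorphisms that induce an isomorphism of adjoint groups [GL, Thm. 0.1 and §8], [FS, Thm. I.9.6].

Now let $G$ be semisimple and simply connected over a global function field $K$, and split by a finite Galois extension $K'/K$. Put $H=\hat G\rtimes\mathrm{Gal}(K'/K)$. Let $\Gamma$ be the absolute Galois group of $K$, and $\Gamma_\Sigma$ its largest quotient unramified outside $\Sigma$. Let $\mathcal A$ be the space of cusp forms, an admissible unitary representation of $G(\mathbb A)$. Throughout, $E$ is a sufficiently large finite extension of $\mathbb Q_\ell(\sqrt p)$, with ring of integers $\mathcal O$.

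**(L2)** For $f\in E[H^m]^{\hat G}$ and $\gamma\in\Gamma^m$ there is an excursion operator $S_f(\gamma)$ on $\mathcal A$, with the following properties.

* These operators commute with one another and with $G(\mathbb A)$.
* They form a *pseudocharacter*: $f\mapsto S_f(\gamma)$ is an algebra homomorphism, compatible with permuting, omitting and multiplying entries of $\gamma$.
* At a fixed level they are continuous in $\gamma$. They factor through $\Gamma_\Sigma^m$ if $K'$ is unramified and the level is hyperspecial outside $\Sigma$.
* If $f$ is defined over $\mathcal O$, they preserve the $\mathcal O$-valued forms.
* There is a decomposition into generalized eigenspaces $\mathcal A=\bigoplus_\sigma\mathcal A_\sigma$. Here $\sigma:\Gamma\to H(\overline{\mathbb Q}_\ell)$ is continuous and semisimple, and the eigenvalue of $S_f(\gamma)$ is $f(\sigma(\gamma))$.

See [VL, §§10–13]. For integral coefficients and non-split groups, see also [Xu] and [GL, §1].

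**(L3)** Let $x$ be a place and $\gamma\in W_{K_x}^m$. Then $S_f(\gamma)$ is given by an element $\mathfrak z_f(\gamma)$ of the Bernstein centre of $G(K_x)$. This element is defined over $E$, and its value at $\pi$ is $f(\varphi_\pi(\gamma))$. See [GL, Thm. 1.1 and §8] and [LH, §§6–7].

### 2.2 Euler–Poincaré functions

Let $G$ be semisimple and simply connected over $F$. The stabilizer $P_c$ of a cell $c$ of its building $\mathcal B$ fixes $c$ pointwise. Fix a chamber $C$. Write $\mathrm{EP}(\pi,\pi')=\sum_i(-1)^i\dim\mathrm{Ext}^i(\pi,\pi')$.

**(E1)** [SS, II.3 and III.4] Let $\pi$ be irreducible. For suitable open normal subgroups $U_c\subset P_c$, it has a finite projective resolution whose $i$-th term is the sum of the $\text{c-Ind}_{P_c}^{G(F)}\pi^{U_c}$ over the $i$-dimensional faces $c$ of $C$. The function
$$f_\pi=\sum_{c\subset \overline C}(-1)^{\dim c}\,\mathrm{vol}(P_c)^{-1}\,\overline{\mathrm{tr}(\,\cdot\mid\pi^{U_c})}\;1_{P_c}$$
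satisfies $\mathrm{tr}\,\pi'(f_\pi)=\mathrm{EP}(\pi,\pi')$. This vanishes if $\pi$ and $\pi'$ have different cuspidal supports.

**(E2)** [SS, III.4] Let $x$ be elliptic and strongly regular. Its fixed set $\mathcal B^x$ is a finite complex, locally constant in $x$. With $O_x(f)=\int_{G(F)}f(g^{-1}xg)\,dg$, the character of $\pi$ is given by
$$\Theta_\pi(x)=\sum_{c\subset\mathcal B^x}(-1)^{\dim c}\,\mathrm{tr}(x\mid\pi^{U_c})=\overline{O_x(f_\pi)}.$$

**(E3)** If $\pi$ is square-integrable and $\pi'$ is irreducible and tempered, then $\mathrm{EP}(\pi,\pi')=\delta_{\pi,\pi'}$ [Me], [OS]. By the Plancherel formula, $f_\pi(1)$ is then the formal degree $d(\pi)>0$. For the trivial representation, $f_{\mathbf 1}(1)\neq0$ [Se].

**(E4)** A test function with trace zero in every irreducible representation is a sum of commutators, so its regular orbital integrals vanish. This is Kazhdan's density theorem; see [HL] for arbitrary characteristic.

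**(E5)** Let $R_{\rm ell}$ be the complexified Grothendieck group of finite-length representations, modulo the span of the properly induced ones. Each Bernstein component contributes a finite-dimensional summand [BDK]. The Hermitian form EP is positive definite on $R_{\rm ell}$.

Indeed, $R_{\rm ell}$ is spanned by tempered representations. On these, Opdam–Solleveld [OS, §7] identify EP, in any characteristic, with the elliptic pairing of $R$-groups. That pairing is positive semidefinite. Its radical is spanned by characters induced from the $R$-groups of proper Levi subgroups, and these correspond to properly induced representations [Ar, §2].

### 2.3 Iwahori level

Let $x$ be a place of $K$ that splits in $K'$. Let $T$ be a split maximal torus of $G_{K_x}$, with Weyl group $\Omega$, and put $X=X_*(T)=X^*(\hat T)$. Let $\mathcal I_x$ be an Iwahori subgroup adapted to $T$, let $\mathcal I_x^1$ be its pro-$p$ radical, and put $T^1=T(K_x)\cap\mathcal I_x^1$.

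The normalized Hecke operators $[\mathcal I_x^1t\mathcal I_x^1]$, for $t$ dominant, are invertible over $\mathcal O$ [Vi]. They generate an action of $T(K_x)/T^1$ on $\mathcal I_x^1$-invariants. For irreducible $\Pi_x$, Jacquet's lemma identifies $\Pi_x^{\mathcal I_x^1}$ with the $T^1$-invariants of the normalized Jacquet module. The $\Omega$-invariant elements of the group algebra act on it through the Bernstein centre.

Let $\gamma\in W_{K_x}$ have image $a\in K_x^\times$. Sending $\lambda\in X$ to the operator $\lambda(a)$ defines an operator-valued point $\eta(\gamma)$ of $\hat T$. By (L1) and (L3),
$$S_f(\gamma)=f(\eta(\gamma))\quad\text{on }\mathcal A^{\mathcal I_x^1},\qquad f\in E[H]^{\hat G}.\tag{2.1}$$

## 3. An exact trace formula

In §§3–6, $G$ is semisimple and simply connected, so $\hat G$ is adjoint. Choose a global field $K$, a place $v$ with $K_v=F$, and a $K$-group with localization $G$ at $v$ [GLo, §3]. We call it $G$ as well. Choose three further places $u,s,w$ that split in $K'$, with the residue field $k_w$ large.

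Put $J=\mathcal I_s^1$. Let $\psi$ be an affine generic character of $J$ in the sense of [GR]; it is nontrivial on every simple affine root subgroup.

**Lemma 3.1.** *If $N$ is the unipotent radical of a proper parabolic subgroup of $G_{K_s}$, then $\psi$ is nontrivial on $J\cap N(K_s)$. Every smooth function on $G(K)\backslash G(\mathbb A)$ that transforms under $J$ by $\psi$ is a cusp form.*

*Proof.* By the Iwasawa and Bruhat decompositions, after conjugating by $J$ the parabolic is defined by a nonzero cocharacter $\lambda$ of $T$. The gradients of the simple affine roots span $X^*(T)_{\mathbb Q}$ and satisfy a linear relation with positive coefficients. So one of them pairs positively with $\lambda$, and its root subgroup lies in $J\cap N(K_s)$.

The value of a constant term at a given point is a linear functional invariant under some such $N(K_s)$. It therefore vanishes on $\psi$-eigenvectors. ∎

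**Proposition 3.2.** *Let $U=J\times U'\subset G(\mathbb A^u)$ be a compact open subgroup, and let $\tau=\psi\otimes\tau'$ be a finite-dimensional smooth representation of $U$. Let $f$ be the product of $f_{\mathbf 1}$ at $u$ with $\mathrm{vol}(U)^{-1}\overline{\mathrm{tr}\,\tau}\,1_U$. Then*
$$\mathrm{tr}(f\mid\mathcal A)=\mathrm{vol}\big(G(K)\backslash G(\mathbb A)\big)\,f(1).$$

The proof adapts methods of Serre, Brown and Quillen for Euler characteristics of groups.

*Proof.* Let $\mathcal B$ be the building at $u$, and put $\Lambda=G(K)\cap U$. The cell stabilizers $\Lambda_c$ are finite. Every finite subgroup of $\Lambda$ is a $p$-group, since it embeds in $J$. By Harder's reduction theory $\Lambda$ has finite covolume, so $\sum_{c\in\Lambda\backslash\mathcal B}|\Lambda_c|^{-1}<\infty$.

By strong approximation and Lemma 3.1, the complex $C_*(\mathcal B)\otimes_\Lambda\tau$ is finite-dimensional, with Euler characteristic $\mathrm{tr}(f\mid\mathcal A)$. The right side of the formula equals $\dim\tau\cdot\chi(\Lambda)$, where
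$$\chi(\Lambda)=\sum_{c\in\Lambda\backslash\mathcal B}(-1)^{\dim c}|\Lambda_c|^{-1}.$$

Let $\mathcal B'\subset\mathcal B$ be the subcomplex of cells with nontrivial stabilizer. We claim that $C_*(\mathcal B')\otimes_\Lambda\tau$ is acyclic. Since stabilizers are finite, this says that the equivariant homology $H_*^\Lambda(\mathcal B',\tau)$ vanishes.

Let $P$ be a proper $K$-parabolic with unipotent radical $N$. Put $\Lambda_P=\Lambda\cap P(K)$ and $\Lambda_N=\Lambda\cap N(K)$. The group $\Lambda_N$ is locally finite, and it is dense in $U\cap N(\mathbb A^u)$. By Lemma 3.1, one of its elements acts on $\tau$ by a nontrivial scalar. So $H_*(\Lambda_N,\tau)=0$, and hence $H_*(\Lambda_P,\tau)=0$. It follows that $H_*^\Lambda(\mathcal T,\tau)=0$, where $\mathcal T$ is the Tits building of $G$ over $K$.

It now suffices to join $\mathcal B'$ to $\mathcal T$ by equivariant maps that are homotopy equivalences. Let $\mathcal S(\Lambda)$ be the poset of nontrivial finite subgroups of $\Lambda$. Consider the relation "$A$ fixes $c$" between $\mathcal S(\Lambda)$ and the cells of $\mathcal B'$, and the same relation for $\mathcal T$. By [Qu, §1], both projections from such a relation are homotopy equivalences if all their fibres are contractible. There are four kinds of fibre.

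* For $c\subset\mathcal B'$, the poset $\mathcal S(\Lambda_c)$ has a largest element.
* For $A\in\mathcal S(\Lambda)$, the set $\mathcal B^A$ is nonempty and convex.
* For $A\in\mathcal S(\Lambda)$, consider $\mathcal T^A$. Since $G$ is simply connected and $[K:K^p]=p$, a theorem of Gille [Gi] places the finite $p$-group $A$ in the unipotent radical of a minimal $K$-parabolic $P_0$. So $A$ fixes the chamber $P_0$ and no opposite chamber. Geodesics contract $\mathcal T^A$ to an interior point of that chamber.
* For a proper $K$-parabolic $P$, consider $\mathcal S(\Lambda_P)$. Its inclusion in the poset of nontrivial locally finite subgroups of $\Lambda_P$ is a homotopy equivalence by Quillen's fibre lemma, because the fibres are directed. The larger poset is contracted by $A\le A\Lambda_N\ge\Lambda_N$.

This proves the claim. Hence $\mathrm{tr}(f\mid\mathcal A)=\dim\tau\cdot\epsilon(\Lambda)$, where $\epsilon(\Lambda)$ is the sum of $(-1)^{\dim c}$ over the finitely many free orbits of cells.

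Choose a decreasing sequence of open normal subgroups $U_i'\subset U'$ with trivial intersection, and put $\Lambda_i=G(K)\cap(J\times U_i')$. Apply the last formula to $(J\times U_i',\psi)$ and to its induction to $U$. This gives $\epsilon(\Lambda_i)=[\Lambda:\Lambda_i]\,\epsilon(\Lambda)$. Therefore
$$\epsilon(\Lambda)=\sum_{c\in\Lambda\backslash\mathcal B,\ \Lambda_c\cap\Lambda_i=1}(-1)^{\dim c}|\Lambda_c|^{-1}.$$
By dominated convergence, the right side tends to $\chi(\Lambda)$. ∎

Fix a character $\chi_w$ of $T(k_w)$ with trivial stabilizer in $\Omega$, and view it as a character of $\mathcal I_w$. Fix a finite set $\Sigma\supset\{v,u,s,w\}$ outside which $K'$ is unramified. Fix a factorizable compact open subgroup $U^0\subset G(\mathbb A^{v,u,s,w})$ that is hyperspecial outside $\Sigma$. Let $e$ be the idempotent attached to the character $\psi\otimes\chi_w\otimes1$ of $J\times\mathcal I_w\times U^0$. Then $G(F)\times G(K_u)$ acts on $e\mathcal A$.

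Apply Proposition 3.2 to each term of $f_\pi$, and use (E3). We obtain a constant $c_0\ne0$ such that
$$\mathrm{tr}(f_\pi\otimes f_{\mathbf 1}\mid e\mathcal A)=c_0\,d(\pi)\quad\text{for every square-integrable }\pi.\tag{3.1}$$

## 4. The global parameters

Call $\sigma$ *relevant* if $\mathcal A_\sigma$ contains an irreducible $\Pi$ with $e\Pi\ne0$ and $\mathrm{tr}\,\Pi_u(f_{\mathbf 1})\ne0$. Such a $\sigma$ factors through $\Gamma_\Sigma$, which acts on $\hat{\mathfrak g}$ by $\mathrm{Ad}\,\sigma$. We identify $\hat{\mathfrak g}$ with its dual by the Killing form, and we fix a generator of $\mathbb Z_\ell(1)$. Let $\Gamma^0\subset\Gamma_\Sigma$ be the subgroup fixing $K'\overline{\mathbb F}_p$.

**Lemma 4.1.** *Let $\sigma$ be relevant.*

(a) *The Zariski closure $H^0$ of $\sigma(\Gamma^0)$ is reductive and contains the image of a principal $SL_2$. In particular, its centralizer in $\hat G$ is trivial.*

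(b) *$H^1(\Gamma_\Sigma,\hat{\mathfrak g})=0$.*

(c) *There are $\gamma_1,\dots,\gamma_g\in\Gamma^0$ with the following properties. Each $\sigma(\gamma_j)$ is strongly regular semisimple; let $\mathfrak t_j$ be its centralizer in $\hat{\mathfrak g}$. A class $c\in H^1(\Gamma_\Sigma,\hat{\mathfrak g}(1))$ vanishes if $c(\gamma_j)\perp\mathfrak t_j$ for all $j$.*

*Proof.* We first show that $\hat{\mathfrak g}$ is pure of weight $0$. By §2.3, the cuspidal support of $\Pi_w$ is a character $\tilde\chi$ of $T(K_w)$ extending $\chi_w$. Since $\Pi_w$ is unitary, $\overline{\tilde\chi}^{\,-1}$ is $\Omega$-conjugate to $\tilde\chi$. The conjugating element fixes $\chi_w$, so it is trivial, and $\tilde\chi$ is unitary. By (L3), the Frobenius eigenvalues on $\hat{\mathfrak g}$ at $w$ have absolute value $1$. Each irreducible summand of $\hat{\mathfrak g}$ is pure of some weight [LL]. Its determinant at $w$ shows that this weight is $0$.

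(a) The group $H^0$ is normal in the reductive closure of $\sigma(\Gamma)$, so it is reductive.

By (E1), $\Pi_u$ has the cuspidal support of the trivial representation. So the Frobenius eigenvalues on $\hat{\mathfrak g}$ at $u$ are $q_u^{\mathrm{ht}\,\alpha}$ for the roots $\alpha$, together with $1$ repeated $r=\mathrm{rank}\,\hat G$ times.

Let $N\in\mathrm{Lie}\,H^0$ be the monodromy operator at $u$. By [De, 1.8.4], the $i$-th graded piece of its monodromy filtration has weight $i$. Hence
$$\dim\ker(\mathrm{ad}\,N)=\dim\mathrm{gr}_0+\dim\mathrm{gr}_1=r.$$
Thus $N$ is regular. Now apply the Jacobson–Morozov theorem in $H^0$.

(b) By (a), $\hat{\mathfrak g}$ has no geometric invariants. Its geometric $H^1$ has weights at least $1$ [De, 3.3.5], so it has no Frobenius invariants. Apply inflation–restriction.

(c) The cohomology group is finite-dimensional, so it suffices to find one suitable $\gamma$ for each $c\ne0$. The restriction of $c$ to $\Gamma^0$ is nonzero, since $\hat{\mathfrak g}^{\Gamma^0}=0$.

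Let $\mathcal G\subset\hat{\mathfrak g}\rtimes H^0$ be the Zariski closure of $(c,\sigma)(\Gamma^0)$. Reductive groups have no algebraic $H^1$, so $\mathcal G\cap\hat{\mathfrak g}$ is a nonzero $H^0$-submodule. Let $h$ be a generic element of the torus of the principal $SL_2$. It is strongly regular. It fixes a nonzero vector of $\mathcal G\cap\hat{\mathfrak g}$, because all $SL_2$-constituents of $\hat{\mathfrak g}$ have odd dimension.

So $\mathcal G$ meets the Zariski open set of pairs $(b,h)$ with $h$ strongly regular and $b\not\perp\hat{\mathfrak g}^h$. The dense subgroup $(c,\sigma)(\Gamma^0)$ meets it too. ∎

## 5. Discreteness

Let $U_{vu}\subset G(F)\times G(K_u)$ be a compact open subgroup, with Hecke algebra $\mathcal H$ over $E$. Let $V$ be the space of $E$-valued forms in $(e\mathcal A)^{U_{vu}}$, and put $V_\sigma=V\cap\mathcal A_\sigma$. Write $\Gamma_F$ for the decomposition group at $v$.

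**Theorem 5.1.** *Let $\sigma$ be relevant, with $V_\sigma\ne0$. After enlarging $E$, there exist a power series ring $(S,\mathfrak m)$ over $E$, a finite free $S$-module $M$ with an $S$-linear action of $\mathcal H$, and a lift $\sigma_S:\Gamma_F\to H(S)$ of $\sigma|_{\Gamma_F}$, such that:*

1. *$M/\mathfrak mM\cong V_\sigma$ as $\mathcal H$-modules.*
2. *For $\gamma\in W_F^m$, the element $\mathfrak z_f(\gamma)$ acts on $M$ by the scalar $f(\sigma_S(\gamma))$.*
3. *$\sigma_S$ is continuous modulo each power of $\mathfrak m$, and the induced map $(\mathfrak m/\mathfrak m^2)^*\to H^1(F,\hat{\mathfrak g})$ is surjective.*

*Proof.* Take $\gamma_1,\dots,\gamma_g$ as in Lemma 4.1. Enlarge $E$ so that $\sigma$ is defined over $E$ and each $\sigma(\gamma_j)$ is $\hat G(E)$-conjugate to some $t_j\in\hat T(E)$. Use such a conjugation to identify $\mathfrak t_j$ with $\mathrm{Lie}\,\hat T$.

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits, and the phrase "for almost all $n$", refer to it.

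**Step 1. Modules at finite level.** By Chebotarev, for each $n$ choose a set $Q_n$ of distinct places $z_{n,1},\dots,z_{n,g}\notin\Sigma$. We require that they split in $K'$, that $q_z\equiv1\pmod{\ell^n}$, and that suitable Frobenius elements $\mathrm{Fr}_{n,j}$ tend to $\gamma_j$ in $\Gamma_\Sigma$. Since $\gamma_j$ fixes $\overline{\mathbb F}_p$, we also have $q_z^{1/2}\to1$ in $E$.

Let $\tau_{n,j}$ be an inertia element at $z_{n,j}$ that maps to our generator of $\mathbb Z_\ell(1)$. Put $\Delta_n=\prod_{z\in Q_n}T(k_z)/\ell^n$. Evaluating a basis of $X$ on the images of the $\tau_{n,j}$ under class field theory gives generators $1+y_{ij}$ of $\Delta_n$. Thus
$$\mathcal O[\Delta_n]=\mathcal O[y_{ij}]\big/\big((1+y_{ij})^{\ell^n}-1\big).$$
Put $S=E[[y_{ij}]]$.

Let $M_n$ be the module of $\mathcal O$-valued forms defined like $V$, except that the level at $Q_n$ is the kernel of $\prod_z\mathcal I_z\to\Delta_n$. Put $N_n=M_n^{\Delta_n}$, the forms of Iwahori level at $Q_n$.

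Decompose $M_n$ according to the double cosets of Iwahori level. The stabilizer of a double coset is a finite $p$-group, so it maps trivially to $\Delta_n$. By Lemma 3.1, cuspidality imposes no further condition. Each double coset therefore contributes either $0$ or $\mathcal O[\Delta_n]$. So $M_n$ is finite free over $\mathcal O[\Delta_n]$, and the norm map identifies $M_n/(y)$ with $N_n$. Choose isomorphisms $M_n\cong N_n\otimes\mathcal O[\Delta_n]$ compatible with these identifications.

**Step 2. The limit.** Let $\mathcal N$ be the $E$-vector space of bounded sequences in $\prod_nN_n[1/\ell]$, modulo the sequences whose norm has limit $0$.

An $\mathcal O[\Delta_n]$-linear operator on $M_n$ is uniquely a polynomial in the $y_{ij}$, of degree less than $\ell^n$ in each variable, with coefficients in $\mathrm{End}_{\mathcal O}(N_n)$. A sequence of such operators thus defines an $S$-linear operator on $\mathcal N[[y]]$. This construction is a ring homomorphism, because each coefficient of $(1+y)^{\ell^n}-1$ tends to $0$.

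Put $\Gamma^*=\Gamma^{\mathbb N}$, with $\Gamma$ embedded diagonally, and extend $\sigma$ by $\sigma((\gamma_n))=\lim\sigma(\gamma_n)$. Let $W_j^*\subset\Gamma^*$ be the product of the Weil groups at the $z_{n,j}$, and $I_j^*$ the product of their inertia groups. Put $\mathrm{Fr}_j=(\mathrm{Fr}_{n,j})_n$ and $\tau_j=(\tau_{n,j})_n$.

On $\mathcal N[[y]]$ we obtain an action of $\mathcal H$, and the following operators, which commute with one another and with $\mathcal H$:

* a pseudocharacter $S_f(\gamma)$ of $\Gamma^*$, by the integrality in (L2);
* operator-valued points $\eta_j(\gamma)$ of $\hat T$, multiplicative in $\gamma\in W_j^*$, which satisfy (2.1).

The points $\eta_j(I_j^*)$ lie in $\hat T(S)$ and are trivial modulo $\mathfrak m$. The coordinates of $\eta_j(\tau_j)$ are the $1+y_{ij}$.

**Step 3. A summand of finite rank.** Since $q_z^{1/2}\to1$, the Iwahori–Hecke algebras at $Q_n$ give in the limit an action of the group $(X\rtimes\Omega)^g$ on $\mathcal N$. The algebra $R=E[X^g]$ acts through the $\eta_j(\mathrm{Fr}_j)$. Summation over $\Omega^g$ is the limit of the trace maps to hyperspecial level, so $\mathcal N^{\Omega^g}=V$.

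The point $t=(t_j)\in\mathrm{Spec}\,R$ has trivial stabilizer in $\Omega^g$. Choose $a\in R$ that separates the points of its orbit. For $m\in\mathcal N$ and $i\ge0$,
$$\sum_{\omega\in\Omega^g}(\omega a)^i\,\omega m\in V.$$
By Cramer's rule, the Vandermonde determinant $\delta$ of the $\omega a$ satisfies $\delta\mathcal N\subset RV$. Also $\delta(t)\ne0$.

The space $RV$ is finite-dimensional, because $R$ is finite over $R^{\Omega^g}$. So $\mathcal N$ is killed by the ideal $\delta\cdot\mathrm{Ann}_R(RV)$, whose zero set is finite near $t$. Hence some element of $R$ acts on $\mathcal N$ as a projector onto the generalized eigenspace $\mathcal N_t$.

The group $\Omega^g$ permutes the spaces $\mathcal N_{\omega t}$ simply transitively. So summation identifies $\mathcal N_t$ with the generalized eigenspace of $R^{\Omega^g}$ in $V$ at the image of $t$. This identification respects $\mathcal H$ and the $S_f(\gamma)$.

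On $V$ we have $S_f(\gamma)=S_f(\lim\gamma)$ by continuity. So by (2.1) the eigenspace just mentioned contains $V_\sigma$. Therefore some polynomial $b$ in our commuting operators acts on $\mathcal N$ as a projector onto a copy of $V_\sigma$.

On $\mathcal N[[y]]$, the iteration $b\mapsto3b^2-2b^3$ converges $\mathfrak m$-adically to an idempotent that commutes with all the operators of Step 2. Let $M$ be its image. For every $k$, the module $M/\mathfrak m^kM$ is a summand of a free $S/\mathfrak m^k$-module, and $M/\mathfrak mM\cong V_\sigma$. So $M$ is finite free over $S$, and (1) holds.

Let $\mathbb T\subset\mathrm{End}_S(M)$ be the $S$-algebra generated by the $S_f(\gamma)$ and the coordinates of the $\eta_j(\mathrm{Fr}_j)$. It is finite over $S$. It is local with residue field $E$, since each generator has a single eigenvalue on $M/\mathfrak mM$, and that eigenvalue lies in $E$.

**Step 4. A representation over $\mathbb T$.** Choose $\beta\in\Gamma^k$ such that the entries of $x=\sigma(\beta)$ topologically generate $\sigma(\Gamma)$. The $\hat G$-orbit of $x\in H^k$ is closed, because $\sigma$ is semisimple. Its stabilizer is trivial by Lemma 4.1(a).

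By Luna's slice theorem, the image of $x$ has an affine open neighbourhood $B\subset H^k/\!/\hat G$ whose preimage $Y\subset H^k$ is a $\hat G$-torsor over $B$. By descent, for every $m$,
$$Y\times H^m\ \cong\ Y\times_B\big((Y\times H^m)/\!/\hat G\big).\tag{5.1}$$
The pseudocharacter at $\beta$ is a point of $B(\mathbb T)$. Lift it to a point $\tilde x\in Y(\mathbb T)$ that reduces to $x$.

For $\gamma\in\Gamma^*$, the case $m=1$ of (5.1) gives a unique $\sigma_{\mathbb T}(\gamma)\in H(\mathbb T)$ such that $(\tilde x,\sigma_{\mathbb T}(\gamma))$ maps to the pseudocharacter at $(\beta,\gamma)$. The cases $m\geq2$ show that $\sigma_{\mathbb T}$ is a homomorphism with the given pseudocharacter. It lifts $\sigma$.

Call a function on $\Gamma^*$ a *limit function* if it has the form $(\gamma_n)\mapsto\lim h_n(\gamma_n)$, where the $h_n:\Gamma_{\Sigma\cup Q_n}\to E$ are continuous and uniformly bounded.

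*Claim.* Let $a\in E[H]$, and let $\nu:\mathbb T\to E$ be a linear functional that kills a power of the maximal ideal. Then $\gamma\mapsto\nu(a(\sigma_{\mathbb T}(\gamma)))$ is a limit function.

By (5.1), $a(\sigma_{\mathbb T}(\gamma))=\sum_ic_iS_{f_i}(\beta,\gamma)$, with $c_i\in\mathbb T$ and $f_i$ independent of $\gamma$. So it suffices to treat $\nu(S_f(\beta,\gamma))$ for all $\nu$.

Consider the functionals that apply an operator to a fixed vector of $M$, take one coefficient in $y$, and then apply a bounded sequence of linear forms on the $N_n$. They separate the points of $\mathbb T$. Since $\mathbb T$ is linearly compact, they span its continuous dual. For these functionals the claim follows from Step 2 and the continuity and integrality in (L2).

**Step 5. Proof that $\mathbb T=S$.** Let $\xi:\mathbb T\to E[\varepsilon]$ be an $E$-algebra homomorphism. Write
$$\xi\circ\sigma_{\mathbb T}=(1+\varepsilon\kappa)\,\sigma,\qquad \xi\circ\eta_j=(1+\varepsilon b_j)\,\bar\eta_j,$$
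where $\bar\eta_j$ is the reduction of $\eta_j$. Here $\kappa:\Gamma^*\to\hat{\mathfrak g}$ is a cocycle and $b_j:W_j^*\to\mathfrak t_j$ is a homomorphism.

By the Claim, $\kappa=\lim\kappa_n$, where the $\kappa_n$ take values in a fixed $\Gamma$-stable lattice $L\subset\hat{\mathfrak g}$. For each $a\ge1$, the function $\kappa_n\bmod\ell^a$ is a cocycle for almost all $n$. Otherwise, choosing a pair at which the cocycle identity fails for each such $n$ would contradict that identity for $\kappa$.

We next show that
$$\kappa|_{I_j^*}=b_j|_{I_j^*},\qquad \mathrm{pr}_{\mathfrak t_j}\,\kappa(\mathrm{Fr}_j)=b_j(\mathrm{Fr}_j).\tag{5.2}$$
The relation between Frobenius and tame inertia, applied to $\kappa_n\bmod\ell^a$, shows in the limit that $\sigma(\gamma_j)$ fixes $\kappa(I_j^*)$. Here we use $q_z\to1$. So $\kappa(I_j^*)\subset\mathfrak t_j$.

At a strongly regular element, invariant functions detect exactly the component of a tangent vector along the centralizer. So (2.1) gives $\mathrm{pr}_{\mathfrak t_j}\kappa(\tau\mathrm{Fr}_j)=b_j(\tau\mathrm{Fr}_j)$ for all $\tau\in I_j^*$. As $\sigma(\tau)=1$, this proves (5.2).

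Suppose now that $\xi$ kills $\mathfrak m$. Then $b_j$, and hence $\kappa$, vanishes on each $I_j^*$. So for almost all $n$, the cocycle $\kappa_n\bmod\ell^a$ is unramified at $Q_n$. It then lies in the finite set $Z^1(\Gamma_\Sigma,L/\ell^a)$, so it is the same for almost all $n$.

Thus $\kappa$ is the pullback, under $\lim:\Gamma^*\to\Gamma_\Sigma$, of a continuous cocycle. By Lemma 4.1(b) it is a coboundary. Hence $\xi(S_f(\gamma))\in E$ for all $f$ and $\gamma$, and $b_j(\mathrm{Fr}_j)=0$ by (5.2).

So $\mathbb T/\mathfrak m\mathbb T$ has no nonzero tangent vectors, and it equals $E$. By Nakayama's lemma and the freeness of $M$, we get $\mathbb T=S$. Let $\sigma_S$ be the restriction of $\sigma_{\mathbb T}$ to $\Gamma_F$. Then (2) follows from (L3).

**Step 6. Continuity.** By the Claim, $\sigma_S\bmod\mathfrak m^k$ takes values in a compact subgroup of $H(S/\mathfrak m^k)$. The kernel of the map from this subgroup to $H(E)$ is pro-$\ell$.

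Let $P'$ be the kernel of $\sigma$ on wild inertia. It is open in wild inertia, and it is $\ell$-divisible, so $\sigma_S$ kills it. The group $\Gamma_F/P'$ has an open subgroup that is procyclic-by-procyclic, so all its subgroups of finite index are open. Every homomorphism from it to a profinite group is therefore continuous.

**Step 7. Surjectivity on tangent spaces.** Let $c_v\in H^1(F,\hat{\mathfrak g}(1))$ be orthogonal, under local duality, to all the classes $\kappa|_{\Gamma_F}$. We must show that $c_v=0$.

By Lemma 4.1(b) and Poitou–Tate duality, $H^1(\Gamma_\Sigma,\hat{\mathfrak g}(1))$ surjects onto $\bigoplus_{x\in\Sigma}H^1(K_x,\hat{\mathfrak g}(1))$. Choose a global class $c$ that restricts to $c_v$ at $v$ and to $0$ at the other places of $\Sigma$.

Given $\kappa$ and $L$ as above, scale $c$ so that it takes values in $L^\vee(1)$ and is integrally trivial at those other places. Apply the reciprocity law to $\kappa_n\cup c$ modulo $\ell^a$. At $z_{n,j}$ the class $c$ is unramified, so the local invariant is $\langle\kappa_n(\tau_{n,j}),c(\mathrm{Fr}_{n,j})\rangle$, up to a universal sign. Taking the limit in $n$ and then in $a$ gives
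$$\sum_j\langle\kappa(\tau_j),c(\gamma_j)\rangle=\pm\langle\kappa|_{\Gamma_F},c_v\rangle=0.$$

By (5.2) and the equality $\mathbb T=S$, the tuple $(\kappa(\tau_j))_j$ runs through all of $\bigoplus_j\mathfrak t_j$ as $\xi$ varies. So $c(\gamma_j)\perp\mathfrak t_j$ for all $j$. Lemma 4.1(c) gives $c=0$. ∎

### Proof of Theorem A for simply connected groups

Let $\pi$ be square-integrable. By (3.1), there is a $\sigma$ with
$$\mathrm{tr}(f_\pi\otimes f_{\mathbf 1}\mid e\mathcal A_\sigma)\ne0.$$
This $\sigma$ is relevant. By (E1) and (L3), the semisimplification of $\sigma|_{W_F}$ is $\varphi_\pi$.

By Bernstein's theory [Be], we can choose $U_{vu}$ so that the invariants of the resolutions (E1) give a finite resolution $P_\bullet$ of $(\pi\boxtimes\mathbf 1)^{U_{vu}}$ by finitely generated projective $\mathcal H$-modules. We may assume it is defined over $E$.

Take $M$ from Theorem 5.1. Then $\mathrm{Hom}_{\mathcal H}(P_\bullet,M)$ is a bounded complex of finite free $S$-modules. Its Euler characteristic can be computed modulo $\mathfrak m$, so it is the nonzero trace above. Some cohomology group is therefore not $S$-torsion.

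These cohomology groups are the groups $\mathrm{Ext}^i_{\mathcal H}((\pi\boxtimes\mathbf 1)^{U_{vu}},M)$. The central element $\mathfrak z_f(\gamma)$ acts on them by $f(\varphi_\pi(\gamma))$ through the first argument, and by $f(\sigma_S(\gamma))$ through the second. Hence
$$f(\sigma_S(\gamma))=f(\varphi_\pi(\gamma))\in E\qquad(\gamma\in W_F).\tag{5.3}$$

Every continuous lift of $\sigma|_{\Gamma_F}$ to $E[t]/t^m$ is conjugate to the image of $\sigma_S$ under some map $S\to E[t]/t^m$. We see this by induction on $m$. Lift the map from the previous stage arbitrarily. The two lifts then differ by a cocycle. By Theorem 5.1(3), we can remove it by changing the map and conjugating. So (5.3) holds for every such lift.

Let $(\rho,N)$ be the Weil–Deligne parameter of $\sigma|_{\Gamma_F}$. Write $\rho(\gamma)=\rho_0(\gamma)\,h_0^{\deg\gamma}$, where $\rho_0$ is semisimple and $h_0$ is a unipotent element of $Z=Z_{\hat G}(\rho_0,N)$. Then $\rho_0$ is conjugate to $\varphi_\pi$, and $h_0\in Z^\circ$.

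Replace $h_0$ by any point of $Z^\circ(E[t]/t^m)$ that lifts it. This gives a continuous lift on $W_F$. The lift is bounded, since unipotent operators have bounded powers, so it extends to $\Gamma_F$. By (5.3), the functions
$$h\longmapsto\mathrm{tr}\big(\mathrm{Ad}(\rho_0(\mathrm{Frob})\,h)^i\big),\qquad i\ge1,$$
are constant along every formal arc in $Z^\circ$ through $h_0$. So they are constant on $Z^\circ$.

A nontrivial torus in $Z^\circ$ would commute with $\rho_0(\mathrm{Frob})$ and act nontrivially on $\hat{\mathfrak g}$, so it would move the eigenvalues. Thus $Z^\circ$ is unipotent. The $L$-parameter attached to $(\rho_0,N)$ has a reductive centralizer contained in $Z$. That centralizer is therefore finite. ∎

## 6. Finiteness

We need two local results.

**Proposition 6.1.** *Let $\gamma\in G(F)$ be strongly regular semisimple. The orbital integral of $f_\pi$ at $\gamma$ is bounded as $\pi$ ranges over all irreducible supercuspidal representations.*

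*Proof.* By (E4), $f_\pi$ has the same orbital integrals as a suitable supercuspidal matrix coefficient. These vanish at non-elliptic $\gamma$ by the Selberg principle. So assume $\gamma$ is elliptic. By (E2), we must bound $\Theta_\pi(\gamma)$.

*An $L^2$ bound.* Let $\omega$ be a compact open set of elliptic strongly regular elements, and let $h$ be a test function supported in $\omega$. Its trace vanishes on properly induced representations. By (E5), there is $\Pi\in R_{\rm ell}$ with $\mathrm{tr}\,\pi'(h)=\mathrm{EP}(\Pi,\pi')$ for all $\pi'$.

Represent $\Pi$ by a virtual representation, and define $f_\Pi$ by conjugate-linear extension. By (E4) and (E2), $O_x(h)=O_x(f_\Pi)=\overline{\Theta_\Pi(x)}$ for $x\in\omega$. As $\mathrm{EP}(\pi,\pi)=1$, the Cauchy–Schwarz inequality gives
$$|\mathrm{tr}\,\pi(h)|^2\le\mathrm{EP}(\Pi,\Pi)=\mathrm{tr}\,\Pi(h)=\int_\omega h(x)\,\overline{O_x(h)}\,dx.$$
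Taking $h=\overline{\Theta_\pi}\,1_\omega$ yields
$$\int_\omega|\Theta_\pi|^2\le\max_{x\in\omega}O_x(1_\omega).\tag{6.1}$$

*Integrality.* Choose an open subgroup $T'$ of the compact centralizer of $\gamma$, independently of $\pi$. We require that it fix $\mathcal B^\gamma$ pointwise, and that all elements of $\gamma T'$ be strongly regular with fixed set $\mathcal B^\gamma$. Give $T'$ volume $1$.

Conjugation $G(F)\times\gamma T'\to G(F)$ is a submersion. So (6.1) gives a constant $C_\gamma$, independent of $\pi$, with $\int_{T'}|\Theta_\pi(\gamma t)|^2dt\le C_\gamma$.

By (E2), $\Theta_\pi$ agrees on $\gamma T'$ with a virtual character of the compact abelian group generated by $\gamma$ and $T'$. Hence
$$\Theta_\pi(\gamma t)=\sum_\mu a_\mu\,\mu(t),$$
a finite sum over characters $\mu$ of $T'$, in which the $a_\mu$ are cyclotomic integers.

For $\alpha\in\mathrm{Aut}(\mathbb C)$, the conjugate representation $\alpha\pi$ is also supercuspidal. Parseval's identity therefore gives $\sum_\mu|\alpha(a_\mu)|^2\le C_\gamma$ for all $\alpha$.

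We now use Burnside's averaging trick. If $a_\mu\ne0$, its norm is a nonzero integer. So the mean of $|\alpha(a_\mu)|^2$ over its conjugates is at least $1$, by the inequality of arithmetic and geometric means. Thus at most $C_\gamma$ of the $a_\mu$ are nonzero. By Cauchy–Schwarz, $|\Theta_\pi(\gamma)|\le C_\gamma$. ∎

**Proposition 6.2.** *Only finitely many irreducible supercuspidal representations have formal degree below a given bound.*

*Proof.* First, every compact open subgroup $U\subset G(F)$ has open commutator subgroup. Indeed, $U$ is Zariski dense, so $\sum_{h\in U}(\mathrm{Ad}\,h-1)\mathfrak g$ is the kernel of the map from $\mathfrak g$ to its $G$-coinvariants. Over $\overline F$ this kernel is an ideal containing all the root spaces. It therefore contains the coroots, which span the Lie algebra of a maximal torus because $G$ is simply connected. So it is all of $\mathfrak g$. For suitable $h_i\in U$, the map $(g_i)\mapsto\prod_i[h_i,g_i]$ is thus a submersion at the identity.

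Let $U_0$ be an open pro-$p$ subgroup of $P_C$, and give it volume $1$. All its open subgroups have finite abelianization. By induction, it has finitely many open subgroups of each index. Its irreducible smooth representations are induced from characters of open subgroups. So their dimensions are powers of $p$, and there are finitely many of each dimension.

Each of them occurs in only finitely many supercuspidal representations [Be]. Fix $k$. For all but finitely many supercuspidal $\pi$, every $U_0$-constituent of $\pi$ then has dimension divisible by $p^k$. For such $\pi$,
$$0<d(\pi)=\sum_{c\subset \overline C}(-1)^{\dim c}\frac{\dim\pi^{U_c}}{[P_c:U_0]}\ \in\ \frac{p^k}{D}\,\mathbb Z,\qquad D=\prod_{c\subset \overline C}[P_c:U_0].$$
So $d(\pi)\ge p^k/D$. ∎

**Proposition 6.3.** *Only finitely many irreducible supercuspidal $\pi$ have $\varphi_\pi$ trivial on a given open subgroup $I'\subset I_F$.*

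*Proof.* Consider all irreducible $\Pi\subset\mathcal A_\sigma$, for all $\sigma$, such that $e\Pi\ne0$, $\mathrm{tr}\,\Pi_u(f_{\mathbf 1})\ne0$, and $\varphi_{\Pi_v}$ is trivial on $I'$.

*Finitely many adjoint parameters occur.* At each $x\in\Sigma\setminus\{v\}$, the representations $\Pi_x$ lie in finitely many Bernstein components. By (L1) and (L3), the Swan conductors of $\mathrm{Ad}\,\sigma$ are therefore bounded at all places of $\Sigma$.

On a curve over a finite field there are only finitely many irreducible lisse sheaves of bounded rank and Swan conductors, up to twist by characters of the constant field. This is a consequence of [LL]; see [EK]. The Frobenius eigenvalues of $\mathrm{Ad}\,\sigma$ at $u$ are fixed, which leaves finitely many twists for each summand. So only finitely many representations $\mathrm{Ad}\,\sigma$ occur.

*A test function at $w$.* Choose a strictly dominant $\lambda\in X$ with $\langle2\rho_P,\lambda\rangle\ne0$ for every proper parabolic $P\supset T$. Here $2\rho_P$ is the sum of the roots in the unipotent radical of $P$. Let $\varpi$ be a uniformizer at $w$. Let $\theta$ be the operator $\lambda(\varpi)$ of §2.3, acting on $(\mathcal I_w,\chi_w)$-eigenvectors.

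The eigenvalues of $\theta$ on our $\Pi_w$ have the form $\lambda(t)$, where $t\in\hat T$ is conjugate to the value of $\varphi_{\Pi_w}$ at a fixed Frobenius element. Since $\hat G$ is adjoint and finitely many $\mathrm{Ad}\,\sigma$ occur, these eigenvalues lie in a finite subset of $\mathbb C^\times$. Choose a polynomial $Q$ that equals $1$ on this set and has $Q(0)=0$.

Let $\pi$ be as in the statement. Let $f$ be the function $f_\pi\otimes f_{\mathbf 1}\otimes e$, with the factor of $e$ at $w$ replaced by $Q(\theta)$. This replacement changes no term of the trace. So (3.1) gives
$$\mathrm{tr}(f\mid\mathcal A)=c_0\,d(\pi).\tag{6.2}$$

*The geometric side.* The support of $f$ lies in a compact set $\mathcal D$ independent of $\pi$. Away from $w$, the components of elements of $\mathcal D$ lie in compact subgroups. At $w$ they lie in $\mathcal I_w\lambda(\varpi)^k\mathcal I_w$ for some $k\ge1$. By the usual contraction argument with the Iwahori factorization, every element of this double coset is conjugate to an element of $\lambda(\varpi)^kT(\mathcal O_w)$.

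So any $\gamma\in G(K)$ with an adelic conjugate in $\mathcal D$ is strongly regular semisimple. It lies in no proper $K$-parabolic. Otherwise its determinant on the Lie algebra of the unipotent radical would have absolute value $1$ away from $w$, but not at $w$, by the choice of $\lambda$. This would contradict the product formula.

By reduction theory, the $g\in G(K)\backslash G(\mathbb A)$ for which $g^{-1}\gamma g\in\mathcal D$ for some such $\gamma$ lie in a compact set. Hence these $\gamma$ form finitely many conjugacy classes. By Lemma 3.1, $f$ maps $L^2(G(K)\backslash G(\mathbb A))$ into a finite-dimensional space of cusp forms. Integrating its kernel over the diagonal gives the Deligne–Kazhdan simple trace formula
$$\mathrm{tr}(f\mid\mathcal A)=\sum_\gamma\mathrm{vol}\big(G_\gamma(K)\backslash G_\gamma(\mathbb A)\big)\,O_\gamma(f^v)\,O_\gamma(f_\pi),$$
where the orbital integrals are taken modulo centralizers.

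The sum is finite, and only the last factor depends on $\pi$. By Proposition 6.1 the sum is bounded. By (6.2), $d(\pi)$ is bounded. Now apply Proposition 6.2. ∎

## 7. General groups and the corollaries

Now let $G$ be any connected reductive group over $F$. Let $G_{\rm sc}$ be the simply connected cover of its derived group. The pullback of an irreducible $\pi$ to $G_{\rm sc}(F)$ is a finite direct sum of irreducible representations [Si]. These are square-integrable if $\pi$ is essentially square-integrable, and supercuspidal if $\pi$ is supercuspidal. By (L1), their parameter is the projection of $\varphi_\pi$ to $\hat G_{\rm ad}\rtimes W_F$.

**Proof of Theorem A.** By §5, this projection is the semisimplification of a discrete parameter $\phi'$. The homomorphism $\phi'|_{SL_2}$ lifts uniquely to $\vartheta:SL_2\to\hat G$. By uniqueness, each element $\varphi_\pi(\gamma)\vartheta(d_\gamma)^{-1}$ centralizes $\vartheta$. So
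$$\phi(\gamma,g)=\varphi_\pi(\gamma)\,\vartheta(d_\gamma)^{-1}\,\vartheta(g)$$
is an $L$-parameter with semisimplification $\varphi_\pi$. It lifts $\phi'$, so it is discrete. ∎

**Proof of Theorem B.** By compatibility with parabolic induction, it suffices to prove the following for every $G$: the supercuspidal $\pi$ with $\varphi_\pi$ trivial on $I'$ all have nonzero vectors fixed by one open subgroup. Passing to a $z$-extension, we may assume that $G_{\rm der}$ is simply connected. Put $D=G/G_{\rm der}$. Shrinking $I'$, we may assume that $I'=I_{F'}$ for a finite Galois extension $F'$ that splits $G$.

By Proposition 6.3, the constituents of the restrictions $\pi|_{G_{\rm der}(F)}$ lie in a finite set. Suppose $\pi$ and $\pi'$ share a constituent. The abelian group $D(F)=G(F)/G_{\rm der}(F)$ has an eigenvector in the finite-dimensional space $\mathrm{Hom}_{G_{\rm der}(F)}(\pi,\pi')$. So $\pi'\cong\pi\otimes\chi$ for a character $\chi$ of $D(F)$.

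By (L1), the parameter of $\chi$, which takes values in $\hat D\subset\hat G$, is trivial on $I'$. So $\chi$ is trivial on the open subgroup $N_{F'/F}D(\mathcal O_{F'})$. This proves the first assertion.

Within one Bernstein component, the cuspidal supports are the unramified twists of one pair $(L,\tau)$. Their parameters are $\gamma\mapsto\varphi_\tau(\gamma)z^{\deg\gamma}$, with $z$ in the torus $(Z(\hat L)^{W_F})^\circ$. Prescribing the Frobenius eigenvalues in a faithful representation of $\hat G\rtimes\mathrm{Gal}(F'/F)$ leaves finitely many $z$. Each cuspidal support carries finitely many irreducible representations. So the fibres are finite. ∎

**Proof of Corollary C.** The discrete parameter in Theorem A is unique up to conjugacy, because a semisimple parameter has at most one essentially tempered lift [GHS, §3.1].

The classifications of Langlands and Harish-Chandra attach to each $\pi$ a conjugacy class of pairs $(L,\delta)$, where $L$ is a Levi subgroup and $\delta$ is essentially square-integrable. Define $\mathcal L(\pi)$ to be the discrete parameter of $\delta$, composed with ${}^LL\to{}^LG$. By (L1) it lifts $\varphi_\pi$, so its fibres are finite by Theorem B.

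It is discrete exactly when $L=G$. A discrete parameter of $L$ is bounded exactly when its image in the dual of the maximal split central torus of $L$ is bounded. By (L1), this means that $\delta$ has unitary central character, that is, that $\pi$ is tempered. ∎

**Proof of Corollary D.** Let $\pi$ be supercuspidal and pure. If $\mathcal L(\pi)$ were nontrivial on $SL_2$, then $\varphi_\pi(\mathrm{Frob})$ would have the eigenvalue $q$ on $\hat{\mathfrak g}$, where $q$ is the order of the residue field. So $\varphi_\pi$ is itself discrete, which means that it is irreducible.

Conversely, if $\varphi_\pi$ is irreducible, then $\pi$ is supercuspidal by (L1). Also $\mathrm{Ad}\,\varphi_\pi$ has finite image, so $\pi$ is pure.

Finally, suppose that $G$ is split, $\pi$ is pure and $\varphi_\pi$ is unramified. Let $(L,\tau)$ be the cuspidal support of $\pi$. Then $\tau$ is pure, so $\varphi_\tau$ is irreducible in $\hat L$. Its image is generated by one semisimple element, so it lies in a maximal torus. Hence $L$ is a torus, and $\tau$ is unramified by class field theory. By the theorem of Borel and Casselman, $\pi$ has a nonzero Iwahori-fixed vector. ∎

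## References

[Ar] J. Arthur, *On elliptic tempered characters*, Acta Math. 171 (1993).

[Be] J. Bernstein, *Le "centre" de Bernstein*, in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

[BDK] J. Bernstein, P. Deligne, D. Kazhdan, *Trace Paley–Wiener theorem for reductive p-adic groups*, J. Analyse Math. 47 (1986).

[BHKT] G. Böckle, M. Harris, C. Khare, J. Thorne, *Ĝ-local systems on smooth projective curves are potentially automorphic*, Acta Math. 223 (2019).

[BPHT] R. Beuzart-Plessis, M. Harris, J. Thorne, *Inductive construction of supercuspidal L-packets*, arXiv:2502.20611.

[CF] S. Cotner, T. Feng, *Local Langlands functoriality for Yu's supercuspidals II: Fargues–Scholze's parametrization*, arXiv:2609.16387.

[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[EK] H. Esnault, M. Kerz, *A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)*, Acta Math. Vietnam. 37 (2012).

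[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GHS] W. T. Gan, M. Harris, W. Sawin, *Local parameters of supercuspidal representations*, with an appendix by R. Beuzart-Plessis, arXiv:2109.07737.

[Gi] P. Gille, *Unipotent subgroups of reductive groups in characteristic p > 0*, Duke Math. J. 114 (2002).

[GL] A. Genestier, V. Lafforgue, *Chtoucas restreints pour les groupes réductifs et paramétrisation de Langlands locale*, arXiv:1709.00978.

[GLo] W. T. Gan, L. Lomelí, *Globalization of supercuspidal representations over function fields and applications*, J. Eur. Math. Soc. 20 (2018).

[GR] B. Gross, M. Reeder, *Arithmetic invariants of discrete Langlands parameters*, Duke Math. J. 154 (2010).

[GV] R. Ganapathy, S. Varma, *On the local Langlands correspondence for split classical groups over local function fields*, J. Inst. Math. Jussieu 16 (2017).

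[Ha] M. Harris, *Incorrigible representations*, arXiv preprint, November 2018.

[HL] G. Henniart, B. Lemaire, *Représentations des espaces tordus sur un groupe réductif connexe p-adique*, Astérisque 386 (2017).

[LH] S. D. Li-Huerta, *Local-global compatibility over function fields*, arXiv:2301.09711.

[LL] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).

[LRS] G. Laumon, M. Rapoport, U. Stuhler, *D-elliptic sheaves and the Langlands correspondence*, Invent. Math. 113 (1993).

[Me] R. Meyer, *Homological algebra for Schwartz algebras of reductive p-adic groups*, in Noncommutative Geometry and Number Theory, Vieweg, 2006.

[NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).

[OS] E. Opdam, M. Solleveld, *Extensions of tempered representations*, Geom. Funct. Anal. 23 (2013).

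[Qu] D. Quillen, *Homotopy properties of the poset of nontrivial p-subgroups of a group*, Adv. Math. 28 (1978).

[Sc] P. Scholze, *On the p-adic cohomology of the Lubin–Tate tower*, arXiv:1506.04022.

[Se] J.-P. Serre, *Cohomologie des groupes discrets*, Ann. of Math. Studies 70 (1971).

[Si] A. Silberger, *Isogeny restrictions of irreducible admissible representations are finite direct sums of irreducible admissible representations*, Proc. Amer. Math. Soc. 73 (1979).

[SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).

[Vi] M.-F. Vignéras, *Pro-p-Iwahori Hecke ring and supersingular $\overline{\mathbb F}_p$-representations*, Math. Ann. 331 (2005).

[VL] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. Amer. Math. Soc. 31 (2018).

[Xu] C. Xue, *Smoothness of cohomology sheaves of stacks of shtukas*, arXiv:2012.12833.
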